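\documentclass[leqno,a4paper]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{question}{Question}[section]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\nil}{\mathbf{nil}\,}
\newcommand{\e}{\epsilon}
\newcommand{\p}{_p^\wedge}
\newcommand{\bracket}[1]{\langle #1\rangle}
\newcommand{\ad}{\mathrm{ad}}
\renewcommand{\P}{\mathscr{P}}

\title{Homotopy nilpotency and torsion in finite H-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Hopkins proved that a connected, homotopy associative finite H-space is
homotopy nilpotent if its homology has no torsion. We prove the converse, at
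every prime. It was previously known for Lie groups, by case by case
calculation. In particular, we determine the connected $p$-compact groups of
finite homotopy nilpotency class.
\end{abstract}

\section{Introduction}

A basic problem on finite H-spaces is to find out how the group theoretic
properties of a multiplication restrict the underlying space. The model
result is Hubbuck's theorem \cite{Hub}, by which tori are, up to homotopy, the
only connected finite complexes with a homotopy commutative multiplication. We
consider the same problem for nilpotency.

Let $X$ be a group-like space, that is, a homotopy associative H-space with a
homotopy inverse. The commutator $\gamma(g,h)=ghg^{-1}h^{-1}$ induces a map
$\bar\gamma:X\wedge X\to X$, and we put
$$\bar\gamma_1=\bar\gamma,\qquad
\bar\gamma_k=\bar\gamma\circ(1\wedge\bar\gamma_{k-1}):X^{\wedge(k+1)}\to X.$$
The homotopy nilpotency class $\nil X$ is the infimum of those $k$ for which
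$\bar\gamma_k$ is null homotopic, and $X$ is called homotopy nilpotent if
$\nil X<\infty$. The following question goes back to Zabrodsky \cite{Z}.

\begin{question}
\label{question}
Which connected finite group-like spaces are homotopy nilpotent?
\end{question}

Hopkins found a sufficient condition by means of the nilpotence theorem
\cite{DHS}.

\begin{theorem}[Hopkins \cite{Ho}]
\label{Hopkins}
A connected finite group-like space with torsion free integral homology is
homotopy nilpotent.
\end{theorem}

Rao \cite{R1} then showed that $\mathrm{Spin}(n)$ is not homotopy nilpotent for
$n\ge7$. Yagita \cite{Y} treated the simply connected Lie groups and Rao
\cite{R2} the remaining ones, with the following outcome.

\begin{theorem}[Rao \cite{R1,R2}, Yagita \cite{Y}]
\label{Rao-Yagita}
If the integral homology of a compact, connected Lie group $G$ has $p$-torsion,
then the $p$-localization of $G$ is not homotopy nilpotent.
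\end{theorem}

The proof of Theorem \ref{Rao-Yagita} uses the classification of Lie groups and
calculations of their Morava K-theory. Beyond Lie groups, torsion is known to
force a single commutator to be nontrivial. Kane \cite{K1} proved this in mod
$p$ homology for $p$ odd, and Iwase \cite{I} and Iwase and Kono \cite{IK},
extending work of Kono and Kozima \cite{KoK}, proved results of this kind for
the adjoint action of a finite loop space. Ordinary homology, however, cannot
detect $\bar\gamma_k$ once $k$ exceeds the dimension of $X$. On the torsion free
side, Kaji and Kishimoto \cite{KK} calculated $\nil X$ for $p$-regular
$p$-compact groups, and Kishimoto \cite{Ki} and Theriault \cite{Th} dealt with
quasi-$p$-regular cases.

The purpose of this article is to answer Question \ref{question} completely.

\begin{theorem}
\label{integral}
A connected finite group-like space $X$ is homotopy nilpotent if and only if
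$H_*(X;\Z)$ is torsion free.
\end{theorem}

Thus homotopy nilpotency of a finite group-like space does not depend on the
multiplication. Theorem \ref{integral} is deduced from the following result at
a single prime, which also tells which Morava K-theory detects the commutators.
We write $-\p$ for the $p$-completion and $\Z_p$ for the $p$-adic integers.

\begin{theorem}
\label{main}
Let $p$ be any prime, and let $X$ be a connected, $p$-complete group-like space
such that $H^*(X;\F_p)$ is finite.
\begin{enumerate}
\item If $H^*(X;\Z_p)$ is torsion free, then $\nil X<\infty$.
\item If $H^*(X;\Z_p)$ has torsion, then the least degree in which it does is
$2(1+p+\cdots+p^{n-1})$ for some $n\ge1$. For this $n$, every $\bar\gamma_k$
induces a nonzero map in reduced $K(n)$-homology. In particular,
$\nil X=\infty$.
\end{enumerate}
\end{theorem}

The first part is the $p$-complete form of Theorem \ref{Hopkins}, and the new
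result is the second. Its proof uses neither a classifying space nor any
classification, so it also gives a uniform proof of Theorem \ref{Rao-Yagita}.

By \cite{AGMV} and \cite{AG}, a connected $p$-compact group is isomorphic to
$G\p\times X'$, where $G$ is a compact, connected Lie group and $X'$ is a
product of exotic $p$-compact groups. These have torsion free cohomology for
$p$ odd. The only one for $p=2$ is the space $\mathrm{DI}(4)$ of \cite{DW},
whose cohomology has torsion in degree $14$. Hence we obtain:

\begin{corollary}
A connected $p$-compact group $G\p\times X'$ has finite homotopy nilpotency
class if and only if $H_*(G;\Z)$ has no $p$-torsion and $X'$ has no factor
$\mathrm{DI}(4)$.
\end{corollary}

The article is arranged in the following way. In section 2, we draw
consequences of homotopy nilpotency for the ring $K(n)_*(X)$. We show that high
$p$-th powers of a central element annihilate the reductions of torsion
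classes, and we settle the case in which $\pi_1(X)$ has torsion. In section 3,
we study an evenly graded Hopf subalgebra $\Gamma$ of $H^*(X;\F_p)$ which
accounts for the torsion when $X$ is simply connected. Section 4 contains the
main step: the elements of $\Gamma$ lift to torsion classes in integral Morava
K-theory. It is proved by moving through a family of spectral sequences which
joins the Bockstein spectral sequence to the Atiyah--Hirzebruch spectral
sequence. In section 5, we find a relation for the $p$-th power of a class dual
to the bottom of $\Gamma$, of the kind found for Lie groups by Rao and Yagita.
In section 6, we combine these results.

\section{Commutator map and Morava K-theory}

Until the proof of Theorem \ref{integral}, $X$ is as in Theorem \ref{main}, with
multiplication $\mu$. The homotopy groups of $X$ are finitely generated
$\Z_p$-modules, and $(\Sigma^\infty X)\p$ is the $p$-completion of a finite
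spectrum. So $X$ behaves as a finite complex for every cohomology theory whose
coefficient groups are finitely generated $\Z_p$-modules. Ordinary (co)homology
has coefficients in $\F_p$ unless others are shown.

We recall what we need from Strickland \cite[\S\S2--3]{St}. Put $R=MU\p$ and fix
$n\ge1$. There is an associative $R$-ring spectrum $E$ such that
$\pi_*E=\Z_p[v^{\pm1}]$ and
$$K=E\wedge_RR/p$$
is $K(n)$, where $v=v_n$ has degree $2(p^n-1)$. For $n=1$ we take instead
$E=KU\p$ with $v$ the Bott class, so that $K$ is a wedge of suspensions of
$K(1)$. The products may be chosen so that the switching map $\tau$ satisfies
\begin{equation}
\label{twist}
\tau_*(a\times b)=(-1)^{|a||b|}b\times a+v\,Qb\times Qa
\end{equation}
in $K$-homology. Here $Q=0$ for $p$ odd. For $p=2$, $Q$ is a $K_*$-linear stable
operation of odd degree which is a derivation. It is defined on the connective
cover of $K$ too, where it lifts the Milnor operation $Q_{n-1}$.

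Let $A=K_*(X)$. This is a finite dimensional algebra over the graded field
$K_*$. We denote its augmentation by $\e$, the kernel of $\e$ by $I$, the
coproduct by $\Delta a=\sum a'\otimes a''$, and the map induced by the inverse
of $X$ by $\chi$. The operation $Q$ is a derivation of $A$ which commutes with
$\chi$ and satisfies $\e Q=0$. The conjugation $(g,h)\mapsto ghg^{-1}$ makes $A$
a left $A$-module, and \eqref{twist} gives
\begin{equation}
\label{ad}
\ad(a)h=\sum\pm a'h\chi(a'')+v\sum a'(Qh)\chi(Qa'').
\end{equation}
We say that $X$ is \emph{$K$-nilpotent} if some $\bar\gamma_k$ induces zero in
reduced $K$-homology.

\begin{lemma}
\label{unipotent}
If $X$ is $K$-nilpotent, then $\ad(I^N)=0$ for some $N$.
\end{lemma}

\begin{proof}
Call an $A$-module unipotent if a power of $I$ annihilates it. Conjugation
commutes with the diagonal, so the iterated reduced diagonal
$\bar\Delta_j:I\to I^{\otimes j}$ commutes with $Q$ and with the action of $A$.
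Here $A$ acts on a tensor product by
$$a(h\otimes h')=\sum\pm\ad(a')h\otimes\ad(a'')h'
+v\sum\ad(a')Qh\otimes\ad(Qa'')h'.$$
In particular, the module of primitives $P=\ker\bar\Delta_2$ is a $Q$-stable
submodule.

Since $ghg^{-1}=\gamma(g,h)h$, we have $\ad(a)h=\bar\gamma_*(a\times h)$ for
$a\in I$ and $h\in P$. Therefore
$$\ad(a_1\cdots a_k)h=\bar\gamma_{k*}(a_1\times\cdots\times a_k\times h)$$
for $a_i\in I$, and $P$ is unipotent. The submodules $\ad(I^s)P$ are
$Q$-stable. By the above formula, $I$ raises the filtration which they induce
on $P^{\otimes j}$, so $P^{\otimes j}$ is unipotent. Now $\bar\Delta_j$ embeds
$\ker\bar\Delta_{j+1}/\ker\bar\Delta_j$ in $P^{\otimes j}$. Also
$\bar\Delta_j=0$ for large $j$, because $X^{\wedge j}$ is $(j-1)$-connected.
Hence $A$ is unipotent.
\end{proof}

We write $\bar t\in K^*(X)$ for the reduction of $t\in E^*(X)$. Torsion always
means $p$-power torsion.

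\begin{lemma}
\label{central}
Let $a\in A$ be a central element of even degree, and let $t\in E^*(X)$ be a
torsion class. Then $\bracket{\bar t,a^{p^r}}=0$ for all large $r$.
\end{lemma}

\begin{proof}
By \cite[\S3]{St}, $R/p^r$ has an associative product for which the reduction
$R/p^r\to R/p$ is a ring map and the Bockstein $\beta_r:R/p^r\to\Sigma R/p^r$ is
a derivation. Put $A_r=(E\wedge_RR/p^r)_*(X)$. An element of $A_r$ lifts to
$A_{r+1}$ if and only if its Bockstein reduces to zero in $A$.

Suppose that $b=a^{p^{r-1}}$ has a lift $b_r\in A_r$, and let $c\in A$ be the
reduction of $\beta_rb_r$. Since $b$ is central, $\beta_r(b_r^p)$ reduces to
$\sum_ib^icb^{p-1-i}=pb^{p-1}c=0$. So $b^p$ lifts to $A_{r+1}$, and by induction
$b_r$ exists for all $r$. If $p^st=0$ and $r>s$, then
$\bracket{t,b_r}\in\pi_*E/p^r$ is annihilated by $p^s$. It is therefore zero
mod $p$.
\end{proof}

\begin{proposition}
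\label{pi_1}
If $\pi_1(X)$ has torsion, then $H^2(X;\Z_p)$ has torsion and $X$ is not
$K$-nilpotent for $n=1$.
\end{proposition}

\begin{proof}
A projection of $\pi_1(X)$ onto a summand $\Z/p^s$ gives an H-map
$X\to B\Z/p^s$ which is injective on $H^2$. Let $L\in E^0(X)$ be the pullback of
the standard line bundle. Its first Chern class is a torsion class which is
nonzero mod $p$. This proves the first assertion, and it shows that
$\bar L\ne1$ by the Atiyah--Hirzebruch spectral sequence. Since
$\mu^*L=L\times L$ and $E$ is central in $K$, evaluation of $\bar L$ is an
algebra map $\lambda:A\to K_*$, different from $\e$. Since $L^{p^s}=1$ and $L-1$
is nilpotent, $L-1$ is a torsion class.

Suppose that $X$ is $K$-nilpotent. Choose a primitive idempotent $e\in A$ of
degree zero with $\e(e)=1$. Then $eAe=K_*e\oplus eIe$ with $eIe$ nilpotent. If
$\lambda(e)=1$, this would give $\lambda=\e$. So $\lambda(e)=0$, that is,
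$\bracket{\bar L-1,e}=-1$. We will show that $e$ is central, which contradicts
Lemma \ref{central}.

Let $J$ be the common value of $I^N$ for large $N$. Then $J^2=J$ and
$1-e\in J$, and $\ad(J)=0$ by Lemma \ref{unipotent}. Let $\mathfrak a$ be a
$Q$-stable two-sided ideal. By \eqref{ad}, we have
$\ad(a)h\equiv ah\bmod\mathfrak aI$ for $h\in\mathfrak a$. Thus
$J\mathfrak a\subset\mathfrak aI$, and iteration gives
$J\mathfrak a\subset\mathfrak aJ$. By \eqref{twist}, the involution $\chi$
permutes the $Q$-stable ideals and reverses their products. It preserves $J$,
so we get $J\mathfrak a=\mathfrak aJ$.

Take $\mathfrak a=AeA$, which is $Q$-stable since $Qe=(Qe)e+e(Qe)$. The ideals
$\mathfrak a$ and $J$ are idempotent and commute. Hence, for large $N$,
$$J\mathfrak a=\mathfrak aJ=(\mathfrak aJ)^N\mathfrak a=A(eJe)^NA=0.$$
It follows that $(1-e)Ae=eA(1-e)=0$, and $e$ is central.
\end{proof}

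\section{Hopf algebras}

\subsection{Admissible pairs}

In this subsection, a Hopf algebra over a field of characteristic $p$ is
understood to be finite dimensional, $\Z/2$-graded and graded commutative, with
nilpotent augmentation ideal. The augmentation ideal of $B$ is written $B^+$. A
differential on $B$ is an odd derivation and coderivation of square zero.

Let $\Gamma$ be a Hopf subalgebra of $B$ consisting of even elements. We call
the pair $(B,\Gamma)$ \emph{admissible} if there is a subspace $W$ of odd
elements such that $\Gamma$ and $W$ generate the algebra $B$ and
\begin{equation}
\label{admissible}
w^2\in\Gamma,\qquad\Delta w\in W\otimes\Gamma+\Gamma\otimes W\qquad(w\in W).
\end{equation}
We may always replace $W$ by $\Gamma W$, and we do so. For an odd linear form
$y$ on $B$ which vanishes on decomposables, let $\partial_y=(1\otimes y)\Delta$.
This is an odd derivation of $B$ which vanishes on $\Gamma$ and maps $W$ into
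$\Gamma$.

\begin{lemma}
\label{basis}
Let $(B,\Gamma)$ be admissible. Then $W$ has a $\Gamma$-basis $z_1,\ldots,z_l$
whose square free monomials form a $\Gamma$-basis of $B$, and
$\Gamma=\bigcap_y\ker\partial_y$. In particular, every even primitive of $B$
lies in $\Gamma$.
\end{lemma}

\begin{proof}
Choose $z_1,\ldots,z_l\in W$ which project to a basis of the odd
indecomposables, and let $y_1,\ldots,y_l$ be the dual forms. The matrix
$(\partial_{y_j}z_i)$ over $\Gamma$ is the identity mod $\Gamma^+$, so it is
invertible. After a $\Gamma$-linear change we have
$\partial_{y_j}z_i=\delta_{ij}$. The algebra $B$ is generated by $\Gamma$ and
the $z_i$, and $z_i^2\in\Gamma$. So the square free monomials span $B$ over
$\Gamma$. Applying the $\partial_{y_j}$ shows that they are independent and that
the common kernel is $\Gamma$. Finally, for $w\in W$ the odd element
$w-\sum_j(\partial_{y_j}w)z_j$ lies in this kernel, so it is zero.
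\end{proof}

\begin{lemma}
\label{homology}
Let $(B,\Gamma)$ be admissible, and let $d$ be a differential on $B$.
\begin{enumerate}
\item If $d\Gamma$ consists of decomposable elements, then $d\Gamma=0$.
\item If $d\Gamma=0$ and $\Gamma'$ is the image of $\Gamma$ in $B'=H(B,d)$, then
$(B',\Gamma')$ is admissible and $\dim B'/\dim\Gamma'=\dim B/\dim\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in\Gamma$ we have $\partial_ydx=\sum\pm dx'\,y(x'')+\sum x'\,y(dx'')$,
where $x',x''\in\Gamma$. Under the first hypothesis this vanishes for all $y$.
Then $dx$ is an odd element of $\Gamma$ by Lemma \ref{basis}, so it is zero.

Suppose that $d\Gamma=0$. For $w\in W$, \eqref{admissible} shows that
$\Delta dw$ is a sum of tensors of even elements. Hence $dw\in\Gamma$ by Lemma
\ref{basis}. As a complex, $B$ is therefore the Koszul complex
$\mathscr K(f;\Gamma)$ of the elements $f_i=dz_i$, graded by the length of
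monomials. The product of $B$ agrees with the Koszul product up to shorter
monomials, and $H_0=\Gamma/(f)=\Gamma'$.

A finite, local, commutative Hopf algebra is a complete intersection, since
after a field extension it is a truncated polynomial algebra \cite[14.4]{W}. So
we can write $\Gamma=S/(g)$ and $\Gamma'=S/(h)$, where $S$ is a power series
ring in $s$ variables and $g,h$ are regular sequences of length $s$ with
$(g)\subset(h)$. Then, as algebras,
$$H(\mathscr K(h;\Gamma))\cong\mathrm{Tor}^S(\Gamma',\Gamma)
\cong H(\mathscr K(g;\Gamma'))=\Gamma'\otimes\Lambda_s,$$
where $\Lambda_s$ is the exterior algebra on $s$ generators of length one. Since
$f$ and $h$ generate the same ideal of $\Gamma$, we also have isomorphisms of
differential algebras
$$\mathscr K(f;\Gamma)\otimes\Lambda_s\cong\mathscr K(f,h;\Gamma)
\cong\mathscr K(h;\Gamma)\otimes\Lambda_l.$$
So $H(\mathscr K(f;\Gamma))$ has dimension $2^l\dim\Gamma'$ and is generated by
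$H_0$ and $H_1$. By induction on length, the same holds for $B'$. The subspace
$W'=H_1$ is represented by cycles in $W$, and it satisfies \eqref{admissible} by
the K\"unneth formula.
\end{proof}

The next lemma allows us to remove the higher terms from a permanent cycle.

\begin{lemma}
\label{rigid}
Let $(B,\Gamma)$ be admissible over $\F_p$, and let $(B_r,d_r)$ be a spectral
sequence of Hopf algebras over the field $\F_p(v)$ with
$B_1=B\otimes\F_p(v)$. Suppose that every element of $\Gamma$ is the constant
term of a permanent cycle in $B\otimes\F_p[v]$. Then $\Gamma$ itself consists of
permanent cycles.
\end{lemma}

\begin{proof}
For each $x\in\Gamma$, choose an even permanent cycle $\tilde x$ with constant
term $x$. Let $O=\F_p[v]_{(v)}$. We define Hopf algebras $L_r$, free over $O$,
with $L_r\otimes_O\F_p(v)=B_r$. Put $L_1=B\otimes O$. Given $L_r$, choose $c$
with $v^cd_rL_r\subset L_r$, and put
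$$L_{r+1}=H(L_r,v^cd_r)/(v\text{-torsion}).$$
Each $\tilde x$ determines a cycle in every $L_r$.

The $v$-Bockstein spectral sequence of $(L_r,v^cd_r)$ is a spectral sequence of
Hopf algebras, and it leads from $L_r/v$ to $L_{r+1}/v$ in finitely many steps.
The reductions of the $\tilde x$ are permanent cycles in it. By induction and
Lemma \ref{homology}, these reductions form a Hopf subalgebra of $L_r/v$ which
gives an admissible pair. Nakayama's lemma now shows that $L_r$, and hence
$B_r$, is generated by odd elements and the cycles $\tilde x$. Consequently
$d_r$ sends every even element of $B_r$ to a decomposable element.

Suppose inductively that $\Gamma\otimes\F_p(v)$ survives to $B_r$, and that its
image $\Gamma_r$ gives an admissible pair. The first part of Lemma
\ref{homology} gives $d_r\Gamma_r=0$, and the second part continues the
induction.
\end{proof}

\subsection{The cohomology of $X$}

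From here to the end of section 5, $X$ is simply connected and $H=H^*(X)$. For
$p=2$, we put $\P^s=\mathrm{Sq}^{2s}$ and $\beta=\mathrm{Sq}^1$. Define
$$\zeta(z)=\beta\P^sz\in H^{2sp+2}\qquad\text{for }z\in H^{2s+1}.$$
For $p=2$, this is $\zeta(z)=z^2$. We use the following structure theorem.

\begin{theorem}[Lin \cite{L1,L2}]
\label{Lin}
Let $Y$ be a simply connected H-space of finite type with $H^*(Y)$ finite. For
$p$ odd, the even indecomposables of $H^*(Y)$ are spanned by the classes
$\zeta(z)$. For $p=2$, $H^*(Y)$ has no even indecomposables provided that the
ring $H_*(Y)$ is associative.
\end{theorem}

This applies to $H$. Indeed, primitive generators of $H^*(X;\Z_p)\otimes\Q$ give
an H-map $X\to\prod_iK(\Q_p,2n_i-1)$. Its homotopy pullback to
$\prod_iK(\Z[1/p],2n_i-1)$ is a simply connected H-space $Y$ of finite type, and
$Y\to X$ is an H-map and a mod $p$ equivalence.

From now on, $\Gamma$ is the subalgebra of $H$ generated by all the $\zeta(z)$
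(compare \cite{K2}). A product of Bocksteins is a Bockstein, so
\begin{equation}
\label{Bockstein}
\Gamma^+\subset\beta H.
\end{equation}

\begin{proposition}
\label{Gamma}
$\Gamma$ is a Hopf subalgebra of $H$, the quotient $\Lambda=H/\Gamma^+H$ is an
exterior algebra on odd primitives, and $(H,\Gamma)$ is admissible.
\end{proposition}

\begin{proof}
By Theorem \ref{Lin}, $H$ is generated by $\Gamma$ and odd elements. So $\Gamma$
contains all $p$-th powers. The operation $\zeta$ is additive, and the Cartan
formula and instability give
\begin{equation}
\label{zeta}
\zeta(az)=a^p\zeta(z)\qquad(a\text{ even},\ z\text{ odd})
\end{equation}
in the cohomology of any space. Applying this in $X\times X$, we see that
$\Delta\zeta(z)=\zeta(\Delta z)$ lies in $\Gamma\otimes\Gamma$. The Hopf algebra
$\Lambda$ is generated by odd elements of square zero. So the second assertion
is the Samelson--Leray theorem \cite{MM}.

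Let $H_*\supset\Lambda_*$ be the dual Hopf algebras, and let
$\mathfrak n\subset H_*$ be the annihilator of $\Gamma$, a two-sided ideal. By
\cite{MM}, $H$ is free over $\Gamma$ and $H_*$ is free over $\Lambda_*$.
Counting dimensions gives $\mathfrak n=H_*\Lambda_*^+$. Hence
$\mathfrak n^2=H_*(\Lambda_*^+)^2$ and
$\mathfrak n^2\cap\Lambda_*=(\Lambda_*^+)^2$.

Let $W$ be the odd part of the annihilator of $\mathfrak n^2$. By the last
equality, $W$ maps onto the primitives of $\Lambda$, so $\Gamma$ and $W$
generate $H$. For $w\in W$ we have $w^2\in\Gamma$, and $\Delta w$ annihilates
$\mathfrak n^2\otimes H_*$, $H_*\otimes\mathfrak n^2$ and
$\mathfrak n\otimes\mathfrak n$. This gives \eqref{admissible}.
\end{proof}

\section{Torsion classes}

In this section $n\ge2$ is arbitrary, and $k(n)$ is the connective cover of
$K=K(n)$. Our goal is the following.

\begin{theorem}
\label{lift}
For every homogeneous $x\in\Gamma^+$, there is a torsion class $t_x\in E^*(X)$
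such that $\bar t_x$ is the image of a class in $k(n)^*(X)$ which lifts $x$.
\end{theorem}

\subsection{A family of spectral sequences}

Colimits below are homotopy colimits, and a pairing of filtered $R$-modules is a
map out of their Day convolution. Let $T^j=\tau_{\ge j|v|}E$ for $j\in\Z$. The
Whitehead tower is lax monoidal, so the product of $E$ gives a pairing
$T\otimes T\to T$.

Let $M$ be the filtered module with $M^i=R$ for $i\in\Z$, in which each map
$M^{i+1}\to M^i$ is multiplication by $p$. Write $v_0^i$ for the generator of
$M^i$. Then $M$ has one $0$-cell $v_0^i$ for each $i$, and one $1$-cell which
identifies the image of $v_0^{i+1}$ with $pv_0^i$. So $M\otimes M$ has cells of
dimension $0$, $1$ and $2$ only. The rule
$v_0^i\otimes v_0^{i'}\mapsto v_0^{i+i'}$ respects the relations, so it extends
over the $1$-cells. It extends over the $2$-cells because $\pi_1R=0$. This
gives a pairing $M\otimes M\to M$, and hence a pairing on the $\Z^2$-filtered
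module $M^i\wedge_RT^j$.

Call $U\subset\Z^2$ an upper set if it is closed under increasing either
coordinate, and put
$$E_U=\mathop{\mathrm{colim}}_{(i,j)\in U}M^i\wedge_RT^j.$$
The Postnikov layer of $E$ in degree $j|v|$ contributes the colimit over the
$j$-th row of $U$. Therefore
\begin{equation}
\label{E_U}
\pi_*E_U=\sum_{(i,j)\in U}\Z_p\,p^iv^j\subset\Q_p[v^{\pm1}].
\end{equation}
It follows that for $U'\subset U$ the cofibre $E_U/E_{U'}$ depends only on
$U\setminus U'$. The sets $\{i\ge0\}$, $\{i=0\}$, $\{i=0,\,j\ge0\}$ and
$\{(i,j)\}$ give $E$, $K$, $k(n)$ and $\Sigma^{j|v|}H\F_p$, respectively.

Let $N$ be the top degree of $H$, and put $a=N!$. For an integer $b\ge0$, define
$$\omega_b(i,j)=ai+bj.$$
For $b\ge1$, put $F_b^s=E_{\{\omega_b\ge s\}}$. The filtered module $F_b$ is the
left Kan extension of $M\wedge_RT$ along the homomorphism $\omega_b$, so it
inherits a pairing. Its layer $F_b^s/F_b^{s+1}$ is the wedge of the
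$\Sigma^{j|v|}H\F_p$ over the points $(i,j)$ with $\omega_b(i,j)=s$. The pairing
on layers is the usual one on each pair of summands, since it is determined
there by its effect on the bottom homotopy group.

Mapping a space into $F_b$ gives a natural spectral sequence $S_r(b)$ with
external products satisfying the Leibniz rule (see, for example, \cite{D}). For
$X$ we have
$$S_1(b)=H\otimes\F_p[v_0^{\pm1},v^{\pm1}],$$
with $v_0^iv^j$ in filtration $\omega_b(i,j)$. The ring
$\F_p[v_0^{\pm1},v^{\pm1}]$ is a bigraded field. It consists of permanent
cycles, since the spectral sequence of a point is concentrated in even degrees.
So the K\"unneth formula for $X\times X$ holds on every page, and $S_r(b)$ is a
spectral sequence of Hopf algebras. To apply section 3, we set $v_0=1$ and
extend scalars to $\F_p(v)$. This operation is exact, and it does not change
whether a homogeneous element is a cycle or a boundary on a given page.

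\begin{lemma}
\label{convergence}
A homogeneous element of $S_1(b)$ of filtration $s$ is a permanent cycle if and
only if it lifts to $(F_b^s)^*(X)$. It is eventually a boundary if and only if
it has a torsion lift. The dimension of $S_\infty(b)$ does not depend on $b$.
\end{lemma}

\begin{proof}
By \eqref{E_U}, the limit of the tower $F_b$ is contractible. The groups
$(F_b^s)^q(X)$ are finitely generated $\Z_p$-modules, hence compact. So an
element which lifts arbitrarily far up the tower is zero, and this gives the
first assertion. The colimit of these groups as $s\to-\infty$ is
$E^q(X)\otimes\Q$, which is also the rationalization of each of them. This gives
the second assertion.

Thus $S_\infty(b)$ is the graded group associated with a filtration of
$E^*(X)\otimes\Q$ by lattices. Multiplication by $v_0$ shows that increasing $s$
by $a$ multiplies a lattice by $p$. So $\dim S_\infty(b)$ is the rank of
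$E^*(X)$ over $\pi_*E$.
\end{proof}

\subsection{Lifts of $\Gamma$}

\begin{proof}[Proof of Theorem \ref{lift}]
We prove the following statement by downward induction on $b=a+1,a,\ldots,1$.
\begin{equation}
\label{induction}
\text{Every element of $\Gamma^+$ is eventually a boundary in $S_r(b)$.}
\end{equation}
Let $b=a+1$. The weights of two distinct comparable points of $\Z^2$ differ by
at least $a$, with equality only if the points differ by $(1,0)$. Hence $d_r=0$
for $r<a$, and $d_a=\pm v_0\beta$. So \eqref{induction} follows from
\eqref{Bockstein}.

Now let $b\ge0$, and assume \eqref{induction} for $b+1$. Let $x\in\Gamma^+$ be
homogeneous. By Lemma \ref{convergence}, $x$ has a torsion lift to $F_{b+1}^0$.
The image of this lift in the layer $F_{b+1}^0/F_{b+1}^1$ has no component
except at the origin. So the lift comes from $E_U$, where
$$U=\{\omega_{b+1}>0\}\cup\{(0,0)\}.$$
Let $(i,j)\in U$ be different from the origin. If $j\le0$, then
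$\omega_b(i,j)\ge\omega_{b+1}(i,j)>0$. If $0<j\le N$, then $j$ divides the
positive integer $\omega_{b+1}(i,j)$, and so
$\omega_b(i,j)=\omega_{b+1}(i,j)-j\ge0$. Hence the upper set
$U'=U\cap\{\omega_b\ge0\}$ has the following properties:
\begin{enumerate}
\item[(i)] $j>N$ at every point of $U\setminus U'$;
\item[(ii)] $j>0$ at every point of $U'\cap\{\omega_b=0\}$ other than the origin.
\end{enumerate}
By (i) and the choice of $N$, the $E_U/E_{U'}$-cohomology of $X$ vanishes in
degree $|x|$. So our lift comes from a class $t\in E_{U'}^*(X)$. This is a
torsion class, because $E_{U'}\to F_{b+1}^0$ is a rational equivalence.

Suppose that $b\ge1$. By (ii), the image of $t$ in $F_b^0/F_b^1$ is a permanent
cycle of $S_1(b)$ of the form $x+{}$terms with positive powers of $v$. Lemma
\ref{rigid} shows that $\Gamma$ consists of permanent cycles in $S_r(b)$. Let
$\Gamma_\infty(b)$ be its image in $S_\infty(b)$. By Lemma \ref{homology},
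$$\dim\Gamma_\infty(b)=\dim S_\infty(b)\cdot\dim\Gamma/\dim H.$$
The same formula holds for $b+1$, where the left hand side is $1$. Lemma
\ref{convergence} now gives $\dim\Gamma_\infty(b)=1$, which is \eqref{induction}
for $b$.

Finally, take $b=0$. Then $U'\subset\{i\ge0\}$, so $t$ maps to a torsion class
$t_x\in E^*(X)$. By (ii), the composite $E_{U'}\to E\to K$ factors through
$k(n)$, and the resulting class in $k(n)^*(X)$ lifts $x$.
\end{proof}

We fix a class $t_x$ for each homogeneous $x\in\Gamma^+$.

\begin{corollary}
\label{detect}
A primitive element $D\in K_*(X)$ of even degree is zero if
$\bracket{\bar t_x,D}=0$ for all $x$.
\end{corollary}

\begin{proof}
The Atiyah--Hirzebruch spectral sequence for $K^*(X)$ is a spectral sequence of
Hopf algebras starting from $H\otimes K_*$. By Theorem \ref{lift}, $\Gamma$
consists of permanent cycles in it. By Lemma \ref{homology}, its last page is
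generated by the image of $\Gamma$ and odd elements. So the $K_*$-algebra
$K^*(X)$ is generated by the $\bar t_x$ and odd elements. An even primitive
annihilates the unit, the decomposables and the odd elements, and the result
follows.
\end{proof}

\section{The lowest torsion}

Put $m_i=1+p+\cdots+p^{i-1}$, with $m_0=0$. Milnor's relation
$\P^sQ_i-Q_i\P^s=Q_{i+1}\P^{s-p^i}$ \cite{M} gives, at every prime,
\begin{equation}
\label{Milnor}
\beta\P^s=\sum_{i\ge0}(-1)^i\P^{s-m_i}Q_i.
\end{equation}

\begin{lemma}
\label{degree}
Suppose that $H^*(X;\Z_p)$ has torsion. Then $\Gamma^+\ne0$, and its least
degree $2m$ is the least degree of torsion in $H^*(X;\Z_p)$. Moreover $m=m_n$
for some $n\ge2$, and $\Gamma^{2m}$ consists of the elements
$$\zeta(z)=(-1)^{n-1}Q_{n-1}z$$
with $z$ a primitive of degree $2m_{n-1}+1$.
\end{lemma}

\begin{proof}
Let $2m\le\infty$ be the least degree of $\Gamma^+$. Below degree $2m$, the Hopf
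algebra $H$ agrees with $\Lambda$. So in that range it is generated by odd
primitives and has no even primitives. Hence every differential of the
Bockstein spectral sequence vanishes in degrees $\le2m-2$, and there is no
torsion below degree $2m$. Thus $m$ is finite, and there is torsion in degree
$2m$ by \eqref{Bockstein}.

We have $m=sp+1$ and $\Gamma^{2m}=\zeta(H^{2s+1})$ for some $s$, and $s\ge1$
since $X$ is simply connected. By \eqref{zeta} and the minimality of $m$,
$\zeta$ kills the decomposables of $H^{2s+1}$. So every element of $\Gamma^{2m}$
is $\zeta(z)$ for a primitive $z$. If $m_i<s$, then $Q_iz$ is an even primitive
of degree less than $2m$, and so it is zero. By \eqref{Milnor}, we must have
$s=m_{n-1}$ for some $n\ge2$, and then $\zeta(z)=(-1)^{n-1}Q_{n-1}z$.
\end{proof}

For the rest of this section, we assume that $H^*(X;\Z_p)$ has torsion, and we
take $n$ and $m$ as in Lemma \ref{degree}. Then $|v|=2m(p-1)\ge2m$. So the
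reduced $k(n)$-homology of $X$, and that of $X\wedge X$, agrees with ordinary
homology in degrees $\le2m$. In this way we regard homology classes of degree
$\le2m$ as classes in $k(n)$-homology and in $K$-homology. Identities among
their products and coproducts in this range remain valid there.

For $D\in H_{2m}(X)$, the value $\bracket{\bar t_x,D}$ lies in
$\pi_{2m-|x|}k(n)$. Therefore
\begin{equation}
\label{pairing}
\bracket{\bar t_x,D}=\begin{cases}\bracket{x,D}&|x|=2m\\0&|x|>2m.\end{cases}
\end{equation}
Let $z_1,z_2,\ldots$ be a homogeneous basis of the primitives of $H$ of degree
less than $2m$. The square free monomials in the $z_i$ form a basis of $H$ below
degree $2m$, and a basis of a complement of $\Gamma^{2m}$ in $H^{2m}$. We choose
$D\in H_{2m}(X)$ which is nonzero on $\Gamma^{2m}$ and zero on this complement.

To calculate $D^p$, we use the cofibre sequence of suspension spectra
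$$X\wedge X\xrightarrow{\bar\mu}X\xrightarrow{\iota}C
\xrightarrow{\partial}\Sigma X\wedge X,$$
where $\bar\mu$ is the stable Hopf construction. Thus $\Sigma C$ is the
suspension spectrum of the projective plane of $X$.

\begin{lemma}
\label{secondary}
Let $c\in k(n)_{2mp}(X\wedge X)$ and $D'\in H_{2m}(X)$ satisfy
$\bar\mu_*c=vD'$. Then there is $\xi\in H_{2mp+1}(C)$ such that $\partial_*\xi$
is the reduction of $c$ and
$$\bracket{\iota^*w,D'}=\pm\bracket{Q_nw,\xi}\qquad\text{for all }w\in H^{2m}(C).$$
\end{lemma}

\begin{proof}
Consider the cofibre sequence
$$\Sigma^{|v|}k(n)\xrightarrow{v}k(n)\to H\F_p\xrightarrow{\delta}
\Sigma^{|v|+1}k(n),$$
in which $\delta$ reduces to $\pm Q_n$. The classes $c$ and $D'$ come from a
common class in the homotopy pullback of
$k(n)\wedge X\wedge X\to k(n)\wedge X\leftarrow\Sigma^{|v|}k(n)\wedge X$. This
pullback is the fibre of $k(n)\wedge X\wedge X\to H\F_p\wedge X$, so it maps to
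the fibre $\Sigma^{-1}H\F_p\wedge C$ of
$H\F_p\wedge X\wedge X\to H\F_p\wedge X$. Let $\xi$ be the image of the common
class. The $3\times3$ diagram of the two cofibre sequences shows that
$\partial_*\xi$ is the reduction of $c$ and that $\delta\xi=\pm\iota_*D'$.
\end{proof}

\subsection{$p$ odd}

The calculation of $\beta\P^m$ in the next proof is the classical one behind the
implication theorems of Browder \cite{B} and Zabrodsky \cite{Z}.

\begin{proposition}
\label{odd}
For $p$ odd, $D$ is primitive and $D^p=\lambda vD$ in $K_*(X)$ for some
$\lambda\in\F_p^\times$.
\end{proposition}

\begin{proof}
The decomposables of $H^{2m}$ are spanned by square free monomials, so $D$ is
primitive. Then $D^p\in H_{2mp}(X)$ is primitive. It is zero, because by Theorem
\ref{Lin} the even indecomposables of $H$ have degree $2$ mod $2p$. Hence
$D^p=vD'$ in $k(n)_*(X)$ for some $D'\in H_{2m}(X)$. Take $\xi$ as in Lemma
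\ref{secondary} for $c=D^{p-1}\times D$.

Let $x\in\Gamma^{2m}$, and write $x=\beta\P^sz$ with $z$ primitive. The integral
Bockstein of $\P^sz$ is primitive, so it defines an H-map $f:X\to Z=K(\Z,2m)$.
This induces a map from the above cofibre sequence to the one for $Z$, whose
third term we call $C_Z$. The mod $p$ reduction of the fundamental class $u$ of
$Z$ extends to $w_Z\in H^{2m}(C_Z)$. Let $w\in H^{2m}(C)$ be its pullback, so
that $\iota^*w=x$.

In integral cohomology, we have
$$\bar\mu^*(u^p)=p\theta,\qquad
\theta=\sum_{0<i<p}\frac1p\binom piu^i\times u^{p-i}.$$
So $u^p$ mod $p$ has an extension to $C_Z$ whose Bockstein is
$\pm\partial^*\theta$. The class $\P^mw_Z$ is another extension of $u^p$. Hence
$\beta\P^mw_Z=\pm\partial^*(\theta+\beta\theta')$ for some $\theta'$. The class
$f_*(D^{p-1}\times D)$ is the reduction of an integral class, since $f_*D$ is,
and so it annihilates $\beta\theta'$. Thus
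\begin{equation}
\label{transpotence}
\bracket{\beta\P^mw,\xi}=\pm\bracket{x^{p-1},D^{p-1}}\bracket{x,D}
=\pm(p-1)!\bracket{x,D}^p=\pm\bracket{x,D}.
\end{equation}

Next, $Q_i\P^sz$ is an even primitive, so it lies in $\Gamma$ by Lemma
\ref{basis}. Hence $Q_ix=-\beta Q_i\P^sz=0$, and $Q_iw=\partial^*\theta_i$ for
some $\theta_i$. For $j>0$, the dual of $\P^j$ kills $D$, since $H_*(X)$ has no
even primitives below degree $2m$. By the Cartan formula it also kills
$D^{p-1}\times D$, and so $\bracket{\P^jQ_iw,\xi}=0$. Now \eqref{Milnor},
\eqref{transpotence} and Lemma \ref{secondary} give
$$\bracket{x,D'}=\pm\bracket{Q_nw,\xi}=\pm\bracket{\beta\P^mw,\xi}
=\pm\bracket{x,D}.$$
This holds for all $x\in\Gamma^{2m}$. So $D'-\lambda D$ annihilates
$\Gamma^{2m}$ for some $\lambda\ne0$. In $K_*(X)$, this class equals
$v^{-1}D^p-\lambda D$, which is primitive. It vanishes by \eqref{pairing} and
Corollary \ref{detect}.
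\end{proof}

\subsection{$p=2$}

Here $m=2^n-1$, and $\Gamma^{2m}$ consists of the squares $z^2=Q_{n-1}z$ of the
primitives $z$ of degree $m$. We first fix the restriction of $D$ to
$\Gamma^{2m}$. We then choose the basis $z_i$ so that $|z_1|=m$,
$\bracket{z_1^2,D}=1$, and $\bracket{z_i^2,D}=0$ for the other $z_i$ of degree
$m$. Let $y\in H_m(X)$ be dual to $z_1$ with respect to the monomial basis.

If $|z_i|<m$, then $z_i^2$ and $Q_{n-1}z_i$ are even primitives of degree less
than $2m$, so they vanish. Also $H_*(X)$ has no even primitives, by Theorem
\ref{Lin}. It follows that $y$ is primitive and
\begin{equation}
\label{D-y}
\Delta D=D\otimes1+y\otimes y+1\otimes D,\qquad QD=y,\qquad Qy=0,\qquad y^2=0.
\end{equation}

\begin{proposition}
\label{two}
For $p=2$, we have $D^2+yDy=vD$ and $Dy+yD=vy$ in $K_*(X)$.
\end{proposition}

\begin{proof}
By \eqref{twist}, the product in $K_*(X\times X)$ is
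$$(g\otimes h)(g'\otimes h')=gg'\otimes hh'+v\,g(Qg')\otimes(Qh)h'.$$
Using \eqref{D-y}, we find that $y'=Dy+yD$ is primitive, that $yy'=yDy$, and
that the reduced coproduct satisfies
$$\bar\Delta(D^2)=y'\otimes y+y\otimes y'+v\,y\otimes y,\qquad
\bar\Delta(yDy)=y'\otimes y+y\otimes y'.$$
Hence $D^2+yDy+vD$ is primitive in $K_*(X)$. The same calculation without $v$
shows that $D^2+yDy$ is an even primitive of $H_*(X)$, so it is zero there.
Thus $D^2+yDy=vD'$ in $k(n)_*(X)$ for some $D'\in H_{2m}(X)$. Take $\xi$ as in
Lemma \ref{secondary} for $c=D\times D+y\times Dy$.

Every class $u$ of degree $m+1$ in the cohomology of a space satisfies
\begin{equation}
\label{square}
Q_n\mathrm{Sq}^mu=(Q_{n-1}u)^2.
\end{equation}
Indeed, both sides are Steenrod operations on $u$, so it suffices to take for
$u$ the product $u_0\cdots u_m$ of the generators of
$H^*((\mathbf RP^\infty)^{m+1})$. Both sides are then
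$u^2\sum_iu_i^{2^{n+1}-2}$.

Let $x=z^2\in\Gamma^{2m}$ with $z$ primitive. Extend the suspension of $z$ to a
class $u$ on the projective plane of $X$. Then $\mathrm{Sq}^mu$ and $Q_{n-1}u$
both extend the suspension of $x$. By the formula for products in the
projective plane \cite{BT}, we have $(Q_{n-1}u)^2=\partial^*(x\times x)$. Apply
Lemma \ref{secondary} to $w=\mathrm{Sq}^mu$ and use \eqref{square}. This gives
$$\bracket{x,D'}=\bracket{x\times x,D\times D+y\times Dy}=\bracket{x,D}.$$
So $D'+D$ annihilates $\Gamma^{2m}$. It is primitive in $K_*(X)$, so it vanishes
there by \eqref{pairing} and Corollary \ref{detect}. This is the first relation,
and applying $Q$ to it gives the second.
\end{proof}

\section{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}, part 2]
The groups $H^0(X;\Z_p)$ and $H^1(X;\Z_p)$ are torsion free. So if $\pi_1(X)$
has torsion, the assertion is Proposition \ref{pi_1}. Otherwise
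$\pi_1(X)\cong\Z_p^r$, and the multiplication gives a homotopy equivalence
$((S^1)^r)\p\times\tilde X\to X$, where $\tilde X$ is the universal cover. So
$X$ and $\tilde X$ have the same least degree of torsion, and the H-map
$\tilde X\to X$ is injective in Morava K-theory. We may therefore assume that
$X$ is simply connected. Take $n$ as in Lemma \ref{degree} and $D$ as in section
5, and suppose that $X$ is $K$-nilpotent. Then $\ad(D)$ is nilpotent by Lemma
\ref{unipotent}.

For $p=2$, \eqref{D-y} gives $\chi(y)=y$ and $\chi(D)=D$. By \eqref{ad} and
Proposition \ref{two}, we have $\ad(D)y=Dy+yD=vy$. Hence $y=0$ in $K_*(X)$.

By Propositions \ref{odd} and \ref{two}, at every prime $D$ is now a primitive
element of $K_*(X)$ with
$$QD=0,\qquad D^p=\lambda vD\qquad(\lambda\in\F_p^\times).$$
So $D^{p^r}$ is a unit of $K_*$ times $D$, for every $r$. Since $\ad(D)$ is
nilpotent, this forces $\ad(D)=0$. By \eqref{ad} we have $\ad(D)h=Dh-hD$, and so
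$D$ is central. Lemma \ref{central} then gives $\bracket{\bar t_x,D}=0$ for all
$x$. This contradicts \eqref{pairing}, because $D$ is nonzero on $\Gamma^{2m}$.
\end{proof}

The next argument is that of Hopkins \cite{Ho}. We include it because a
$p$-complete $X$ is not a finite complex.

\begin{proof}[Proof of Theorem \ref{main}, part 1]
Choose a finite spectrum $F$ with torsion free homology and
$F\p\simeq(\Sigma^\infty X)\p$. Stably, $\bar\gamma$ is adjoint to a map $f$ from
$F$ to the endomorphism ring spectrum $F^\vee\wedge F\p$ of $F\p$, where $F^\vee$
is the dual of $F$. The Hopf algebra $H^*(X;\Z_p)\otimes\Q$ is primitively
generated, so $f$ is rationally trivial. Since $MU\wedge F$ is a free
$MU$-module and $MU_*(F^\vee\wedge F\p)$ is torsion free, $1_{MU}\wedge f$ is
null. By the nilpotence theorem \cite{DHS}, some smash power of $f$ is null.
Thus some $g=\bar\gamma_k$ is stably null after $p$-completion.

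We now work with $p$-complete spaces. By the suspension theorem, $\Sigma^sg$ is
null for some $s\ge2$. The space $X^{\wedge s}$ is the completion of a finite
complex $V$ whose cells, other than the base point, have dimension at least
$s$. Let $V_i$ be the subcomplex formed by the first $i$ of these cells. Suppose
that $\bar\gamma_{s+ik}$ factors through
$(V/V_i)\wedge X^{\wedge ik}\wedge X$, which is true for $i=0$. We obtain
$\bar\gamma_{s+(i+1)k}$ by composing with $1\wedge g$. On the bottom cell of
$V/V_i$ this composite is null, since $\Sigma^sg$ is. So the factorization
holds for $i+1$. When $V_i=V$, we get $\bar\gamma_{s+ik}\simeq*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{integral}]
One direction is Theorem \ref{Hopkins}. If $H_*(X;\Z)$ has $p$-torsion, then the
second part of Theorem \ref{main} applies to $X\p$. The map $X\to X\p$ is an
H-map and a $K(n)$-equivalence for $n\ge1$. So every $\bar\gamma_k$ for $X$ is
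essential.
\end{proof}

\end{document}
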